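\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{mathpazo}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assump}[theorem]{Assumptions}

\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cF{\mathcal{F}}

\begin{document}
\title[Continuity of the velocity of RWRE]{Continuity of the velocity of RWRE at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Random walk in random environment, velocity, ballistic behavior, uniform law of large numbers, spanning forests.}
\subjclass[2020]{60K37, 82D30, 82C41.}

\begin{abstract}
We prove that the velocity of a random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\geq 2$, is a continuous function of the single-site law, with no assumption of small disorder, symmetry or ballisticity. In particular, the speed tends to zero at the boundary of the ballistic regime. We also show that the law of large numbers holds uniformly over all laws with a given ellipticity constant, and that exponential tilts of any one law attain every velocity in the open unit $\ell^1$-ball. The proof combines the recent solutions of the directional zero--one and ballisticity conjectures with finite-volume estimates that survive a change of the law. One of these is a new criterion for exponential decay of backtracking probabilities, obtained by resampling cycles in a spanning forest.
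\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}
The most basic quantity attached to a random walk in a random environment (RWRE) is its velocity. In dimension one, Solomon's formula \cite{So75} expresses it in terms of the law of the environment, and shows that the speed vanishes continuously when the walk stops being ballistic. For $d\geq 2$ no general formula is known, and even the mean local drift does not decide whether the velocity is zero \cite{BSZ03}. In this article we address the question of whether the velocity is nevertheless continuous in the law. This includes the question of whether the transition from zero to positive speed can occur by a jump.

For uniformly elliptic i.i.d.\ environments, the existence of a deterministic velocity in every dimension is itself recent. It follows from the work of Sznitman and Zerner \cite{SZ99,Ze02} together with the directional zero--one law, proved by Zerner and Merkl \cite{ZM01} for $d=2$ and by OpenAI \cite{OAI1} for $d\geq 3$. It is also now known that directional transience implies ballisticity \cite{OAI2} and, as shown by Ram\'irez, Rolla, Sabot and Weng \cite{RRSW}, Sznitman's condition (T). All these theorems concern one fixed law, and they do not assert any uniformity in it.

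Previous work on the dependence of the velocity on the law assumes small disorder, a special structure, or a ballisticity condition. Sabot \cite{Sa04} expanded the velocity around homogeneous environments, and Guo \cite{Guo16} computed its linear response to perturbations of a walk satisfying the polynomial condition of \cite{BDR14}. Sznitman's effective criterion \cite{Sz02} shows that condition (T') is stable under small changes of the law. To our knowledge, no general result describes the velocity near the boundary of the ballistic regime.

We prove continuity at every uniformly elliptic law, in every dimension $d\geq 2$. Two phenomena have to be excluded. A small change of a law with zero velocity could produce a walk that moves fast, but only after a very long time. A small change of a ballistic law could produce rare traps that take up a positive fraction of the time. We exclude each of them by a condition on the environment in a finite box. We now set up the model and state the results.

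\subsection{The model}
Fix $d\geq 2$ and let $V:=\{\pm e_1,\dots,\pm e_d\}$. An \emph{environment} is a family $\omega=(\omega(x))_{x\in\Z^d}$ of probability vectors $\omega(x)=(\omega(x,e))_{e\in V}$. Its \emph{quenched law} $P_{x,\omega}$ is the law of the Markov chain $(X_n)_{n\geq 0}$ with $X_0=x$ and
$$
P_{x,\omega}(X_{n+1}=y+e\,|\,X_n=y)=\omega(y,e),\qquad y\in\Z^d,\ e\in V.
$$

\begin{assump}\label{assump}
We fix $\kappa\in(0,\frac1{2d}]$ and consider only random environments such that:
\begin{enumerate}
\item[A1.] the vectors $\omega(x)$, $x\in\Z^d$, are independent, with a common law $\mu$;
\item[A2.] $\mu$ is supported on the set $\mathcal P_\kappa$ of probability vectors whose entries are all at least $\kappa$.
\end{enumerate}
\end{assump}

Let $\M_\kappa$ be the set of probability measures on $\mathcal P_\kappa$. We give it the weak topology, in which it is compact. For $\mu\in\M_\kappa$ we write $\PP_\mu$ for the law of the environment and $\E_\mu$ for its expectation. The \emph{annealed law} is $P^\mu_x:=\E_\mu(P_{x,\omega})$, with expectation $E^\mu_x$. By \cite{SZ99,Ze02,ZM01,OAI1} there is a deterministic vector $v(\mu)\in\R^d$, the \emph{velocity}, such that
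$$
\lim_{n\to\infty}\frac{X_n}{n}=v(\mu)\qquad P_0^\mu\text{-a.s.}
$$
We call $\mu$ \emph{ballistic} if $v(\mu)\neq 0$. Given $\ell\in\R^d\setminus\{0\}$, we denote by $A_\ell:=\{X_n\cdot\ell\to+\infty\}$ the event of transience in direction $\ell$.

\subsection{Main results}
Our first result settles the question above.

\begin{theorem}\label{thm:cont}
For every $d\geq 2$ and $\kappa\in(0,\frac1{2d}]$, the map $v:\M_\kappa\to\R^d$ is continuous.
\end{theorem}

The weak topology allows both small changes of the transition probabilities at all sites and changes of order one at a small density of sites. An immediate consequence is that the ballistic transition has no jump.

\begin{cor}
If ballistic laws $\mu_k\in\M_\kappa$ converge to a law that is not ballistic, then $v(\mu_k)\to0$. Along any continuous path in $\M_\kappa$ from a non-ballistic law to a ballistic law $\mu$, the speed takes every value in $[0,|v(\mu)|]$.
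\end{cor}

Our second result says that the time needed to observe the velocity to a given precision stays bounded over all of $\M_\kappa$, including near the transition.

\begin{theorem}\label{thm:unif}
For every $\varepsilon>0$ and $p\in\N$ there is $C=C(d,\kappa,\varepsilon,p)<\infty$ such that
$$
\sup_{\mu\in\M_\kappa}P_0^\mu\left(\left|\frac{X_n}{n}-v(\mu)\right|_\infty>\varepsilon\right)\leq\frac{C}{n^{p}}\qquad\text{for all }n\geq1.
$$
\end{theorem}

This bound fails for $d=1$, where slowdown probabilities can decay only polynomially \cite{DPZ96}.

Finally, we consider the effect of an external field. For $\theta\in\R^d$ let $\mu^\theta$ be the image of $\mu$ under the map $\pi\mapsto\pi^\theta$, where
$$
\pi^\theta(e):=\frac{\pi(e)\exp(\theta\cdot e)}{\sum_{e'\in V}\pi(e')\exp(\theta\cdot e')},\qquad e\in V.
$$

\begin{theorem}\label{thm:tilt}
Let $\mu\in\M_\kappa$. For every $w\in\R^d$ with $|w|_1<1$ there is $\theta\in\R^d$ with $v(\mu^\theta)=w$. In particular, there is $\theta$ such that $P_0^{\mu^\theta}(A_\ell)=0$ for every $\ell\neq0$.
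\end{theorem}

Thus every law, however disordered and asymmetric, can be tuned by a field to be transient in no direction, or to be ballistic with arbitrarily small speed in any prescribed direction.

Two limitations should be stated. First, our proofs use the preprints \cite{OAI1,OAI2,RRSW}, through Theorem \ref{thm:input} below. Second, we obtain no explicit modulus of continuity, and the constant in Theorem \ref{thm:unif} comes from compactness. In particular, we do not determine how fast the speed vanishes at the transition.

Near a law with zero velocity, we count visits to hyperplanes, following an idea of Zerner \cite{Ze02}, and apply a martingale concentration inequality. Near a ballistic law, the main point is an exponential bound on backtracking with constants that are uniform in the law. For a fixed law, such bounds were derived from finite-size criteria by multiscale renormalization in \cite{Sz02,BDR14,GR20}. Proposition \ref{prop:criterion} gives one with explicit constants after a single coarse-graining step. Its proof uses Kalikow's averaging with respect to the Green's function \cite{K81}, and a resampling argument in the spirit of Wilson's cycle popping \cite{Wi96} and of the Moser--Tardos algorithm \cite{MT10}. We then control traps by means of many disjoint tubes and deduce bounds on regeneration times. This last part follows the scheme of Sznitman \cite{Sz00,Sz01}.

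Section \ref{sec:prelim} collects notation and the results that we quote. Theorems \ref{thm:cont}, \ref{thm:unif} and \ref{thm:tilt} are proved in Sections \ref{sec:cont}, \ref{sec:unif} and \ref{sec:tilt}, in this order.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
We write $x_i:=x\cdot e_i$, and $(\cF_n)$ for the filtration generated by the path of the walk. Once a direction $e\in V$ has been chosen, the \emph{level} of $x$ is $x\cdot e$, and we set
$$
T_j:=\inf\{n\geq0:X_n\cdot e\geq j\},\qquad D_e:=\{X_n\cdot e\geq X_0\cdot e\text{ for all }n\}.
$$
The hitting time of a site $x$ is $H_x$, and $S_L:=\inf\{n\geq0:|X_n-X_0|_\infty=L\}$.

Neighborhoods are taken in $\M_\kappa$. Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $d$, $\kappa$, a reference law $\mu$ and any parameters already fixed, but never on the law $\nu$ ranging over a neighborhood of $\mu$.

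We use two elementary facts repeatedly. First, if $f$ is a continuous function of finitely many of the vectors $\omega(x)\in\mathcal P_\kappa$, then
\begin{equation}\label{eq:local}
\nu\mapsto\E_\nu(f)\quad\text{is continuous on }\M_\kappa.
\end{equation}
Second, for every $e\in V$ and $\nu\in\M_\kappa$,
\begin{equation}\label{eq:slab}
\Big\{\inf_nX_n\cdot e>-\infty\Big\}\subset A_e\qquad P_0^\nu\text{-a.s.}
\end{equation}
Indeed, from any level at most $k$ the walk reaches a level at most $-j$ within $k+j$ steps with probability at least $\kappa^{k+j}$. Hence infinitely many visits to levels at most $k$ force the infimum to be $-\infty$.

\subsection{Regeneration times}
Let $e\in V$ and suppose that $P_0^\nu(A_e)=1$. Put $\tau_0:=0$, and let $\tau_1<\tau_2<\dots$ be the times $n\geq1$ such that
$$
X_i\cdot e<X_n\cdot e\leq X_j\cdot e\qquad\text{for all }i<n\leq j.
$$
By \cite{SZ99}, we have $P_0^\nu(D_e)>0$ and all the $\tau_k$ are finite. The pieces $(X_{\tau_k+i}-X_{\tau_k})_{0\leq i\leq\tau_{k+1}-\tau_k}$, $k\geq0$, are independent under $P_0^\nu$. For $k\geq1$ they have the law of the initial piece under $P_0^\nu(\,\cdot\,|D_e)$. If $\tau_2-\tau_1$ is integrable, then
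\begin{equation}\label{eq:vel}
v(\nu)=\frac{E_0^\nu(X_{\tau_2}-X_{\tau_1})}{E_0^\nu(\tau_2-\tau_1)}.
\end{equation}

\subsection{Ballisticity conditions}
For $e\in V$, condition (T) in direction $e$ can be stated as follows: $P_0^\mu(A_e)=1$ and, for some $c>0$,
\begin{equation}\label{eq:T}
E_0^\mu\Big(\exp\Big(c\max_{n\leq\tau_1}|X_n|_\infty\Big)\Big)<\infty.
\end{equation}
See \cite{Sz01,Sz02} for the equivalence with the formulation in terms of exit probabilities from slabs.

\begin{theorem}\label{thm:input}
Let $d\geq2$, $\mu\in\M_\kappa$ and $\ell\neq0$.
\begin{enumerate}
\item[(i)] $P_0^\mu(A_\ell)\in\{0,1\}$; see \cite{ZM01} for $d=2$ and \cite[Theorem 1.1]{OAI1} for $d\geq3$.
\item[(ii)] If $P_0^\mu(A_\ell)=1$, then $v(\mu)\cdot\ell>0$; see \cite[Theorem 1.1]{OAI2}.
\item[(iii)] If $P_0^\mu(A_\ell)=1$, then \emph{(T)} holds in direction $\ell$; see \cite[Corollary 5]{RRSW}.
\end{enumerate}
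\end{theorem}

We need two consequences of this theorem.

\begin{lemma}\label{lem:dich}
Let $\mu\in\M_\kappa$.
\begin{enumerate}
\item[(a)] If $v(\mu)=0$, then $P_0^\mu(D_e)=0$ for every $e\in V$.
\item[(b)] If $|\ell|_1=1$ and $v(\mu)\cdot\ell>0$, then there are $a,c>0$ such that
\begin{equation}\label{eq:seed}
P_0^\mu(X_{S_L}\cdot\ell<aL)\leq e^{-cL}\qquad\text{for all large }L\in\N.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
If $P_0^\mu(D_e)>0$, then $P_0^\mu(A_e)>0$ by \eqref{eq:slab}. Hence $v(\mu)\cdot e>0$ by (i) and (ii), which proves (a).

For (b), choose $e\in V$ with $v(\mu)\cdot e>0$ and use the regeneration times in direction $e$. By (iii) and \eqref{eq:T}, the radii
$$
\rho_k:=\max_{\tau_k\leq n\leq\tau_{k+1}}|X_n-X_{\tau_k}|_\infty,\qquad k\geq 0,
$$
have an exponential moment. They are independent, and identically distributed for $k\geq1$. The vector $w:=E_0^\mu(X_{\tau_2}-X_{\tau_1})=\lim_k X_{\tau_k}/k$ is a positive multiple of $v(\mu)$, so $w\cdot\ell>0$. By Chernoff's bound, for small $\gamma>0$ and large $L$, we have
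$$
\sum_{k\leq\gamma L}\rho_k<L\qquad\text{and}\qquad X_{\tau_k}\cdot\ell-\rho_k\geq\tfrac12k\,w\cdot\ell\quad\text{for all }k\geq\gamma L
$$
outside an event of probability at most $e^{-cL}$. The first inequality gives $\tau_k\leq S_L\leq\tau_{k+1}$ for some $k\geq\gamma L$. The second then gives $X_{S_L}\cdot\ell\geq\frac12\gamma L\,w\cdot\ell$.
\end{proof}

\subsection{Exit laws and spanning forests}
Let $\Lambda\subset\Z^d$ be finite, and let $p$ be the transition kernel of a Markov chain that leaves $\Lambda$ almost surely from every starting point. For a map $F:\Lambda\to\Z^d$, we call $(u,F(u))$ the \emph{arrow} at $u$ and set $W(F):=\prod_{u\in\Lambda}p(u,F(u))$. We call $F$ a \emph{forest} if its arrows form no cycle. Following the arrows of a forest from $0\in\Lambda$ leads to a first point outside $\Lambda$, denoted by $\mathrm{exit}(F)$. The Markov chain tree theorem (see \cite[Chapter 6, Section 3]{FW} or \cite{Wi96}) states that the chain started at $0$ leaves $\Lambda$ at $z$ with probability
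\begin{equation}\label{eq:tree}
\frac1Z\sum_{F\text{ forest}:\ \mathrm{exit}(F)=z}W(F),\qquad\text{where}\quad Z:=\sum_{F\text{ forest}}W(F)>0.
\end{equation}

\section{Proof of Theorem \ref{thm:cont}}\label{sec:cont}

Subsection \ref{sec:zero} treats neighborhoods of laws with zero velocity. The next three subsections contain the estimates needed near ballistic laws, and the last one combines them.

\subsection{Laws with zero velocity}\label{sec:zero}

\begin{proposition}\label{prop:zero}
Suppose that $v(\mu)=0$ and let $\varepsilon>0$. There are a neighborhood $\cN$ of $\mu$ and constants $c,C$ such that
$$
P_0^\nu(|X_n|_\infty>\varepsilon n)\leq Ce^{-cn}\qquad\text{for all }\nu\in\cN,\ n\geq1.
$$
In particular, $|v(\nu)|_\infty\leq\varepsilon$ for all $\nu\in\cN$.
\end{proposition}

\begin{proof}
It suffices to bound $P_0^\nu(X_n\cdot e>\varepsilon n)$ for a fixed $e\in V$. Set
$$
\varphi_\nu(m):=P_0^\nu(X_i\cdot e\geq0\text{ for all }i\leq m).
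$$
By Lemma \ref{lem:dich}(a), $\varphi_\mu(m)\to0$ as $m\to\infty$. Fix an integer $N\geq4/\varepsilon$ and put $M_0:=0$. We can choose positive integers $m_1,\dots,m_N$ one after another, with $M_k:=m_1+\dots+m_k$, so that
\begin{equation}\label{eq:mk}
\kappa^{-M_{k-1}}\varphi_\nu(m_k)<N^{-2},\qquad k=1,\dots,N,
\end{equation}
holds for $\nu=\mu$. By \eqref{eq:local}, it also holds for all $\nu$ in a neighborhood $\cN$ of $\mu$. Fix such a $\nu$ and write $M:=M_N$.

Let $j\geq1$ and consider the successive excursions of the walk into the half-space $\Pi_j:=\{x:x\cdot e\geq j\}$. Each begins with a visit to level $j$. Call the $k$-th excursion \emph{long} if the walk remains in $\Pi_j$ during its first $m_k$ steps. Condition on the path up to the start of the $k$-th excursion, and suppose that no earlier excursion was long. This path has made at most $M_{k-1}$ steps from sites of $\Pi_j$. Its quenched probability is therefore a product $w_{\rm in}w_{\rm out}$, where $w_{\rm in}\in[\kappa^{M_{k-1}},1]$ depends only on $\omega$ in $\Pi_j$, and $w_{\rm out}$ depends only on $\omega$ outside $\Pi_j$. The quenched probability $g$ that the new excursion is long depends only on $\omega$ in $\Pi_j$, and has mean $\varphi_\nu(m_k)$. Hence the annealed conditional probability that it is long equals
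\begin{equation}\label{eq:long}
\frac{\E_\nu(w_{\rm in}\,g)}{\E_\nu(w_{\rm in})}\leq\kappa^{-M_{k-1}}\varphi_\nu(m_k)<N^{-2}.
\end{equation}

Let $B_j$ be the event that $T_{j+M}<\infty$ and that level $j$ is visited at most $N$ times before $T_{j+M}$. On $B_j$, level $j+M$ is reached during one of the first $N$ excursions, and this excursion is long. Summing \eqref{eq:long} over the index of the first long excursion gives
$$
P_0^\nu(B_j\,|\,\cF_{T_j})\leq\frac1N.
$$
Moreover $B_j\in\cF_{T_{j+M}}$. Thus, as $j$ runs through a residue class modulo $M$, the variables $\mathbf 1_{B_j}-P_0^\nu(B_j|\cF_{T_j})$ are martingale differences. Each class has at most $\lceil n/M\rceil$ elements in $[1,n]$. Applying the Azuma--Hoeffding inequality to each class, we obtain
\begin{equation}\label{eq:azuma}
P_0^\nu\Bigg(\sum_{j=1}^n\mathbf 1_{B_j}>\frac{2(n+M)}{N}\Bigg)\leq M\exp\Big(-\frac{2n}{MN^2}\Big).
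\end{equation}

Finally, if $1\leq j\leq X_n\cdot e-M$ and $B_j$ does not occur, then level $j$ is visited more than $N$ times before time $n$. There are at most $n/N$ such levels, so
$$
X_n\cdot e\leq M+\frac nN+\sum_{j=1}^n\mathbf 1_{B_j}.
$$
For $n\geq(N+2)M$, and outside the event in \eqref{eq:azuma}, the right side is at most $4n/N\leq\varepsilon n$. Smaller values of $n$ are covered by increasing $C$.
\end{proof}

\subsection{A deterministic bound on backward exits}
Fix $\ell\in\R^d$ with $|\ell|_1=1$ and an integer $K\geq1$. A step from $u$ to $u'$ is \emph{forward} if $(u'-u)\cdot\ell\geq1$. A set is \emph{$K$-connected} if any two of its points can be joined within it by steps of $\ell^\infty$-length at most $K$. We call a finite set $R\subset\Z^d$ \emph{admissible} if it is contained in a $K$-connected set $A$ with $0\in A$ and $|A|\leq(K+1)|R|$.

\begin{lemma}\label{lem:forest}
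Let $\Lambda\subset\Z^d$ be finite, with $0\in\Lambda$. For $u\in\Lambda$, let $p(u,\cdot)$ be a probability measure on $\{u':|u'-u|_\infty\leq K\}$ that gives mass $f(u)>0$ to forward steps. For $h>0$, the probability that the chain started at $0$ leaves $\Lambda$ at a point $z$ with $z\cdot\ell\leq-h$ is at most
$$
\sum_{\substack{R\subset\Lambda\text{ admissible}\\|R|\geq h/K}}\ \prod_{u\in R}\frac{1-f(u)}{f(u)}.
$$
\end{lemma}

\begin{proof}
Since $f>0$, the chain leaves $\Lambda$ almost surely and \eqref{eq:tree} applies. Let $(\Phi(u))_{u\in\Lambda}$ be independent, with $\Phi(u)$ distributed according to $p(u,\cdot)$ conditioned on the step being forward. To \emph{repair} a set of arrows means to replace each non-forward arrow in it, say the one at $u$, by $(u,\Phi(u))$.

Let $F$ be a forest with $W(F)>0$ and $\mathrm{exit}(F)\cdot\ell\leq-h$. First repair the path of arrows from $0$ to $\mathrm{exit}(F)$. Then, as long as the current map has a cycle, choose one by a fixed rule and repair it. Every cycle contains a non-forward arrow, and a replaced arrow is never changed again. Hence the procedure stops, and it produces a forest $F'$. Let $R$ be the set of sites whose arrows were replaced.

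We claim that $R$ is admissible and that $|R|\geq h/K$. Suppose that a path or cycle being repaired has $n_+$ forward arrows and $n_-$ other arrows. Its total displacement in direction $\ell$ is at least $n_+-Kn_-$. This displacement is zero for a cycle and at most $-h$ for the initial path. Thus $n_++n_-\leq(K+1)n_-$ in both cases, and $n_-\geq h/K$ for the initial path. The repair adds exactly $n_-$ new sites to $R$. Consequently, the set $A$ of starting points of the arrows of all repaired paths and cycles satisfies $0\in A$, $R\subset A$ and $|A|\leq(K+1)|R|$. Since $F$ has no cycle, each repaired cycle passes through a site whose arrow was replaced earlier. So $A$ is $K$-connected, and the claim follows.

For a fixed $F$, the probability that the procedure produces a given set $R$ and given new endpoints $\phi=(\phi(u))_{u\in R}$ is at most $\prod_{u\in R}p(u,\phi(u))/f(u)$. These probabilities add up to one. It follows that
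$$
\sum_{F\text{ forest}:\ \mathrm{exit}(F)\cdot\ell\leq-h}W(F)\leq\sum_R\ \sum_{(F,\phi)}W(F)\prod_{u\in R}\frac{p(u,\phi(u))}{f(u)}.
$$
Here $R$ ranges over the sets in the statement. The inner sum is over pairs $(F,\phi)$ such that the arrows of $F$ on $R$ are non-forward and the map $F'$, equal to $\phi$ on $R$ and to $F$ elsewhere, is a forest. For fixed $R$, the correspondence $(F,\phi)\mapsto(F',F|_R)$ is injective, and
$$
W(F)\prod_{u\in R}p(u,\phi(u))=W(F')\prod_{u\in R}p(u,F(u)).
$$
Summing over all forests $F'$ and all non-forward choices of $F|_R$ bounds the inner sum by $Z\prod_{u\in R}(1-f(u))/f(u)$. Dividing by $Z$ and using \eqref{eq:tree} completes the proof.
\end{proof}

\subsection{Uniform bounds on backtracking}
We keep $\ell$ and $K$ as above, and assume now that $K\geq d$. Let $b\in\N$ and $L:=Kb$. For $x\in\Z^d$ put $[x]:=(\lfloor x_1/b\rfloor,\dots,\lfloor x_d/b\rfloor)$, and define
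$$
\beta(x):=P_{x,\omega}\big(([X_{S_L}]-[x])\cdot\ell<1\big),\qquad r(u):=\max_{x:\,[x]=u}\frac{\beta(x)}{1-\beta(x)}.
$$
Some $e\in V$ has $e\cdot\ell\geq1/d$. Taking $L$ steps in this direction changes $[x]$ by the forward step $Ke$. Hence
\begin{equation}\label{eq:rbound}
1-\beta(x)\geq\kappa^L\qquad\text{and}\qquad r(u)\leq\kappa^{-L}.
\end{equation}
The variables $r(u)$ are identically distributed, and $r(u)$ is a continuous function of the vectors $\omega(y)$ with $|[y]-u|_\infty\leq K$. Set
$$
\Delta:=(2K+1)^d\qquad\text{and}\qquad\Gamma:=(2\Delta)^{2(K+1)}.
$$

\begin{proposition}\label{prop:criterion}
Let $\nu\in\M_\kappa$. If, for some $s\in(0,1]$,
\begin{equation}\label{eq:criterion}
\E_\nu\big(r(0)^s\big)<(2\Gamma)^{-\Delta},
\end{equation}
then
$$
P_0^\nu\Big(\inf_nX_n\cdot\ell\leq-t\Big)\leq8\cdot2^{-t/L}\qquad\text{for all }t>0.
$$
\end{proposition}

\begin{proof}
Let $Y_0=0,Y_1,Y_2,\dots$ be the positions of the walk at the successive iterates of the stopping time $S_L$. Under $P_{0,\omega}$ this is a Markov chain, and $|[Y_{k+1}]-[Y_k]|_\infty\leq K$. We may assume that $h:=t/b-K-1>0$, as the bound is trivial otherwise. If $X_n\cdot\ell\leq-t$ for some $n$, then $Y_k\cdot\ell\leq-t+L$ for some $k$, and therefore $[Y_k]\cdot\ell\leq-h$.

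Fix $\omega$ and $N\in\N$, and let $\Lambda_N:=\{u\in\Z^d:|u|_\infty\leq N,\ u\cdot\ell>-h\}$. Let $q_N(\omega)$ be the quenched probability that $[Y]$ first leaves $\Lambda_N$ at a point $z$ with $z\cdot\ell\leq-h$. The process $[Y]$ need not be Markov, so we replace it by a chain with the same exit law.

Let $G(x)$ be the expected number of visits of $Y$ to $x$ before $[Y]$ leaves $\Lambda_N$. It is finite by ellipticity. Put $\bar G(u):=\sum_{[x]=u}G(x)$ and $\Lambda:=\{u\in\Lambda_N:\bar G(u)>0\}$. For $u\in\Lambda$ define
$$
p(u,u'):=\frac1{\bar G(u)}\sum_{x:\,[x]=u}G(x)\,P_{x,\omega}\big([X_{S_L}]=u'\big).
$$
The probability $1-f(u)$ of a non-forward step from $u$ is a convex combination of the numbers $\beta(x)$ with $[x]=u$. Thus $f(u)>0$ and $(1-f(u))/f(u)\leq r(u)$. Summing the equation satisfied by $G$ over each block gives
$$
\bar G(u')=\mathbf 1_{\{u'=0\}}+\sum_{u\in\Lambda}\bar G(u)p(u,u'),\qquad u'\in\Lambda_N.
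$$
In particular, $p$ has no transitions from $\Lambda$ to $\Lambda_N\setminus\Lambda$. Since the chain with kernel $p$ leaves $\Lambda$ almost surely, this linear system on $\Lambda$ has a unique solution. So $\bar G$ is the Green's function of that chain started at $0$. For $z\notin\Lambda_N$, both that chain and $[Y]$ therefore exit at $z$ with probability $\sum_{u\in\Lambda}\bar G(u)p(u,z)$. Lemma \ref{lem:forest} now yields
\begin{equation}\label{eq:quenched}
q_N(\omega)\leq\sum_{\substack{R\text{ admissible}\\|R|\geq h/K}}\ \prod_{u\in R}r(u).
\end{equation}

It remains to average over $\omega$. A $K$-connected set of $n$ points containing $0$ is traced by a walk of at most $2n$ steps around a spanning tree, so there are at most $\Delta^{2n}$ such sets. The number of admissible sets of size $k$ is thus at most $\sum_{n\leq(K+1)k}(2\Delta^2)^n\leq\Gamma^k$. The variables $r(u)$ are independent when $u$ ranges over one of the $\Delta$ residue classes of $\Z^d$ modulo $2K+1$. By H\"older's inequality,
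$$
\E_\nu\Big(\prod_{u\in R}r(u)^{s/\Delta}\Big)\leq\big(\E_\nu(r(0)^s)\big)^{|R|/\Delta}\leq(2\Gamma)^{-|R|}.
$$
Since $q_N\leq q_N^{s/\Delta}$ and $y\mapsto y^{s/\Delta}$ is subadditive, \eqref{eq:quenched} gives
$$
\E_\nu(q_N)\leq\sum_{k\geq h/K}2^{-k}\leq2^{1-h/K}\leq8\cdot2^{-t/L}.
$$
The result follows on letting $N\to\infty$.
\end{proof}

From now until the end of the section, $\mu$ is a fixed ballistic law and $v:=v(\mu)$. After applying a symmetry of the lattice, we may assume that $v_1>0$. Levels and regeneration times refer to the direction $e_1$, and $D:=D_{e_1}$. Choose $\lambda>\max_{i\geq2}|v_i|/v_1$ and define
$$
\mathcal C_t:=\{x\in\Z^d:x_1>-t\text{ and }|x_i|<\lambda x_1+t\text{ for }2\leq i\leq d\}.
$$

\begin{proposition}\label{prop:space}
There are a neighborhood $\cN_0$ of $\mu$ and constants $c_0,p_0,C>0$ such that every $\nu\in\cN_0$ satisfies $P_0^\nu(A_{e_1})=1$, $P_0^\nu(D)\geq p_0$ and, for all $t>0$,
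\begin{align}
P_0^\nu(X_n\notin\mathcal C_t\text{ for some }n)&\leq Ce^{-c_0t},\label{eq:cone}\\
P_0^\nu(X_{\tau_1}\cdot e_1>t)&\leq Ce^{-c_0t}.\label{eq:width}
\end{align}
\end{proposition}

\begin{proof}
Let $\ell$ be one of the vectors $e_1$ and $\lambda e_1\pm e_i$, $i\geq2$, normalized so that $|\ell|_1=1$. Then $v\cdot\ell>0$. Take $a$ and $c$ from \eqref{eq:seed}, and fix an integer $K\geq\max\{d,2/a\}$. If $(y-x)\cdot\ell\geq aL$, then $([y]-[x])\cdot\ell\geq aK-1\geq1$. Hence $\E_\mu(\beta(x))\leq e^{-cL}$ for all $x$ when $b$ is large. By Markov's inequality, a union bound and \eqref{eq:rbound},
$$
\E_\mu\big(r(0)^s\big)\leq\big(2e^{-cL/2}\big)^s+\kappa^{-sL}\,b^d\,e^{-cL/2}.
$$
Fix $s\in(0,1]$ with $s\log(1/\kappa)<c/2$. The right side tends to zero as $b\to\infty$, whereas $\Gamma$ and $\Delta$ do not depend on $b$. So \eqref{eq:criterion} holds at $\mu$ for some $b$, and by \eqref{eq:local} it holds in a neighborhood of $\mu$ with the same $K$, $b$ and $s$. Let $\cN_0$ be the intersection of these neighborhoods over the $2d-1$ directions. Proposition \ref{prop:criterion} gives \eqref{eq:cone}.

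By \eqref{eq:cone} and \eqref{eq:slab}, $P_0^\nu(A_{e_1})=1$. Choose $t_0\in\N$ so that the right side of \eqref{eq:cone} is at most $\frac12$ for $t=t_0$. Forcing the first $t_0$ steps to be $e_1$ shows that $P_0^\nu(D)\geq p_0:=\kappa^{t_0}/2$.

We prove \eqref{eq:width} as in \cite{Sz01}. On $D^c$, let $J$ be the highest level reached before the first visit to a negative level. If $J\geq m\geq1$, then either the walk leaves $\mathcal C_m$, or it goes to a negative level from one of the at most $Cm^{d-1}$ sites of $\mathcal C_m$ at level $m$. By the quenched Markov property, translation invariance and \eqref{eq:cone},
$$
P_0^\nu(J\geq m,\,D^c)\leq Cm^{d-1}e^{-c_0m}.
$$
Since $P_0^\nu(D^c)\leq1-p_0$, there is $\gamma>0$, independent of $\nu\in\cN_0$, such that
$$
\zeta_\nu:=E_0^\nu\big(e^{\gamma(J+1)}\mathbf 1_{D^c}\big)\leq1-\frac{p_0}2.
$$
The time $\tau_1$ is found by successive trials. The first starts at $T_1$. A trial fails when the walk goes below the level at which the trial began, and the next one starts when the walk first exceeds its previous maximal level. Until it fails, a trial uses only vectors $\omega(x)$ that had not been used when it began. Conditionally on the past, it is therefore a copy of the annealed walk stopped at its first negative level. A failed trial raises the starting level by the corresponding value of $J+1$, and $\tau_1$ is the start of the first trial that never fails. Hence
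$$
E_0^\nu\big(e^{\gamma X_{\tau_1}\cdot e_1}\big)=e^\gamma P_0^\nu(D)\sum_{k\geq0}\zeta_\nu^k\leq\frac{2e^\gamma}{p_0}.
$$
This gives \eqref{eq:width}, after decreasing $c_0$ and increasing $C$.
\end{proof}

\subsection{Uniform bounds on traps}
The next estimate is the one that fails in dimension one. Put $C_*:=\lceil16/v_1\rceil$.

\begin{proposition}\label{prop:trap}
For every $\delta>0$ there are a neighborhood $\cN_\delta$ of $\mu$ and constants $c,L_0$ such that, for all $\nu\in\cN_\delta$, all integers $L\geq L_0$ and all $x\in\Z^d$ with $x_1\geq-L$,
$$
\PP_\nu\Big(P_{x,\omega}(T_L\leq C_*L)<e^{-\delta L}\Big)\leq e^{-cL^2}.
$$
\end{proposition}

\begin{proof}
Choose $\eta\in(0,1)$ with $\eta\,(\log(1/\kappa)+10/v_1)\leq\delta$. For $m\in\N$ pick $z\in\Z^d$ with $|z-mv|_\infty\leq1$. For large $m$ we have $z_1\geq mv_1/2$ and $|z|_1\leq2m$. Define
$$
\xi(y):=-\log P_{y,\omega}(H_{y+z}\leq3m).
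$$
This is a continuous function of the vectors $\omega(y')$ with $|y'-y|_1\leq3m$, and $0\leq\xi(y)\leq2m\log(1/\kappa)$.

For any $\eta'\in(0,1)$, the law of large numbers under $\mu$ shows that $P_{0,\omega}(|X_m-z|_1\leq\eta'm)\geq\frac12$ with $\PP_\mu$-probability tending to one as $m\to\infty$. On this event, ellipticity gives $\xi(0)\leq\log2+\eta'm\log(1/\kappa)$. Therefore $\E_\mu(\xi(0))=o(m)$. We fix a large $m$ with $\E_\mu(\xi(0))<\eta m$. By \eqref{eq:local},
$$
\cN_\delta:=\{\nu\in\M_\kappa:\E_\nu(\xi(0))<\eta m\}
$$
is a neighborhood of $\mu$.

Let $Q:=\lceil31m/v_1\rceil$, $I:=\lfloor\eta L/Q\rfloor$ and $n:=\lceil2L/z_1\rceil$. For large $L$ we have $mn\leq5L/v_1$. Consider the sites
$$
y_{i,j}:=x+iQe_2+jz,\qquad0\leq i<I,\quad0\leq j\leq n.
$$
Suppose that $|y_{i,j}-y_{i',j'}|_1\leq6m$. The first coordinate gives $|j-j'|\leq12/v_1$. Then $|i-i'|Q\leq6m+24m/v_1<Q$, so $i=i'$. It follows that the sums
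$$
\Xi_i:=\sum_{j=0}^{n-1}\xi(y_{i,j}),\qquad0\leq i<I,
$$
are independent. Within each sum, the terms whose indices $j$ lie in one residue class modulo $\lfloor12/v_1\rfloor+1$ are also independent. These terms are bounded and have mean less than $\eta m$. Hoeffding's inequality, applied to each class, gives $\PP_\nu(\Xi_i>2\eta mn)\leq e^{-cL}$ for large $L$. Since $I\geq cL$, we obtain
$$
\PP_\nu(\Xi_i>2\eta mn\text{ for all }0\leq i<I)\leq e^{-cL^2}.
$$

If $\Xi_i\leq2\eta mn$ for some $i$, let the walk take $iQ\leq\eta L$ steps in direction $e_2$ and then visit $y_{i,1},\dots,y_{i,n}$ in turn, using at most $3m$ steps for each. It ends at a level at least $-L+nz_1\geq L$, after at most $\eta L+3mn\leq C_*L$ steps. By the strong Markov property, this has quenched probability at least $\kappa^{\eta L}e^{-2\eta mn}\geq e^{-\delta L}$.
\end{proof}

\subsection{Conclusion of the proof}

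\begin{proposition}\label{prop:moments}
Let $\mu$ be ballistic and $p\in\N$. There are a neighborhood $\cN$ of $\mu$ and a constant $C$ such that
$$
E_0^\nu\big(|X_n-nv(\nu)|_1^{2p}\big)\leq Cn^p\qquad\text{for all }\nu\in\cN,\ n\geq1.
$$
\end{proposition}

\begin{proof}
Let $q:=2p+1$ and $\delta:=c_0/(2q)$, with $c_0$ from Proposition \ref{prop:space}, and take $\cN:=\cN_0\cap\cN_\delta$. For a large integer $u$, put
$$
L:=\Big\lceil\frac q{c_0}\log u\Big\rceil\qquad\text{and}\qquad B:=\mathcal C_L\cap\{x:x_1<L\}.
$$
Then $|B|\leq CL^d$ and $e^{\delta L}\leq C\sqrt u$. If $\tau_1>u$ and $X_{\tau_1}\cdot e_1\leq L$, then $T_L\geq\tau_1>u$. In that case the walk either leaves $\mathcal C_L$ or stays in $B$ up to time $u$.

By Proposition \ref{prop:trap}, outside a set of environments of probability at most $CL^de^{-cL^2}$, the walk leaves $B$ within $C_*L$ steps with probability at least $e^{-\delta L}$, from every starting point in $B$. Combining this with the quenched Markov property, \eqref{eq:cone} and \eqref{eq:width}, we find
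$$
P_0^\nu(\tau_1>u)\leq Ce^{-c_0L}+CL^de^{-cL^2}+\big(1-e^{-\delta L}\big)^{\lfloor u/(C_*L)\rfloor}\leq Cu^{-q}.
$$
As $P_0^\nu(D)\geq p_0$, the moments of order $2p$ of $\tau_1$ and of $\sigma_k:=\tau_{k+1}-\tau_k$, $k\geq1$, are bounded uniformly over $\nu\in\cN$.

By \eqref{eq:vel}, the i.i.d.\ vectors $U_k:=X_{\tau_{k+1}}-X_{\tau_k}-\sigma_kv(\nu)$, $k\geq1$, are centered. They satisfy $|U_k|_1\leq2\sigma_k$, because $|v(\nu)|_1\leq1$. There are at most $n$ regeneration times in $[1,n]$, so
$$
|X_n-nv(\nu)|_1\leq2\tau_1+\max_{k\leq n}\Big|\sum_{j=1}^{k}U_j\Big|_1+2\max_{1\leq k\leq n}\sigma_k.
$$
By the Doob and Marcinkiewicz--Zygmund inequalities, the middle term has moment of order $2p$ at most $Cn^p$. The corresponding moment of the last term is at most $Cn$, and that of the first is at most $C$.
\end{proof}

We can now prove Theorem \ref{thm:cont}. If $v(\mu)=0$, continuity at $\mu$ is the last assertion of Proposition \ref{prop:zero}. If $v(\mu)\neq0$, Proposition \ref{prop:moments} with $p=1$ gives a neighborhood $\cN$ of $\mu$ such that
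$$
\sup_{\nu\in\cN}\left|\frac{E_0^\nu(X_n)}n-v(\nu)\right|_1\leq\frac C{\sqrt n}.
$$
For each $n$, the map $\nu\mapsto E_0^\nu(X_n)$ is continuous by \eqref{eq:local}. Thus $v$ is a uniform limit of continuous functions on $\cN$, and so it is continuous at $\mu$. \qed

\section{Proof of Theorem \ref{thm:unif}}\label{sec:unif}

Fix $\varepsilon$ and $p$. We claim that every $\mu\in\M_\kappa$ has a neighborhood $\cN_\mu$ and a constant $C_\mu$ such that
\begin{equation}\label{eq:locunif}
P_0^\nu\big(|X_n-nv(\nu)|_\infty>\varepsilon n\big)\leq C_\mu n^{-p}\qquad\text{for all }\nu\in\cN_\mu,\ n\geq1.
\end{equation}
If $\mu$ is ballistic, this follows from Proposition \ref{prop:moments} and Markov's inequality. Otherwise, apply Proposition \ref{prop:zero} with $\varepsilon/2$ in place of $\varepsilon$. In the resulting neighborhood we have $|v(\nu)|_\infty\leq\varepsilon/2$. The event in \eqref{eq:locunif} then forces $|X_n|_\infty>\varepsilon n/2$, which has probability at most $Ce^{-cn}$. This proves the claim.

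By compactness, finitely many of the neighborhoods $\cN_\mu$ cover $\M_\kappa$. The theorem holds with $C$ equal to the largest of the corresponding constants. \qed

\section{Proof of Theorem \ref{thm:tilt}}\label{sec:tilt}

For $|\theta|_\infty\leq\rho$, all the laws $\mu^\theta$ belong to $\M_{\kappa'}$ with $\kappa':=\kappa e^{-2\rho}$. The map $\theta\mapsto\mu^\theta$ is continuous by bounded convergence. Theorem \ref{thm:cont} therefore shows that $\theta\mapsto v(\mu^\theta)$ is continuous on $\R^d$.

For $\pi\in\mathcal P_\kappa$, the function $\psi(t):=\log\sum_{e\in V}\pi(e)\exp(t\,\theta\cdot e)$ is convex and vanishes at $0$. Hence
$$
\sum_{e\in V}\pi^\theta(e)\,\theta\cdot e=\psi'(1)\geq\psi(1)\geq|\theta|_\infty+\log\kappa.
$$
This bounds from below the local drift in direction $\theta$ at every site of the tilted environment. Under the quenched law, $X_n\cdot\theta$ differs from the sum of these drifts along the path by a martingale with bounded increments. Dividing by $n$ and passing to the limit gives $v(\mu^\theta)\cdot\theta\geq|\theta|_\infty+\log\kappa$. For $|w|_1<1$ we deduce that
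$$
\big(v(\mu^\theta)-w\big)\cdot\theta\geq(1-|w|_1)\,|\theta|_\infty+\log\kappa.
$$
The right side is positive on every sufficiently large Euclidean sphere centered at the origin. By Brouwer's fixed point theorem, a continuous vector field on a closed ball that points outward on the boundary has a zero. Thus $v(\mu^\theta)=w$ for some $\theta$.

Finally, take $w=0$. If $P_0^{\mu^\theta}(A_\ell)>0$ for some $\ell\neq0$, then parts (i) and (ii) of Theorem \ref{thm:input} would give $v(\mu^\theta)\cdot\ell>0$, a contradiction. \qed

\end{document}
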